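\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{question}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Monodromy of ample divisors and ambient isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Monodromy, Mapping class group, Vanishing cycle, Ambient isotopy}

\begin{abstract}
Let $S$ be a smooth divisor of a $4$-jet ample line bundle on a simply connected
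projective manifold $X$ of dimension at least four, for instance a hypersurface
of degree at least four in projective space. We determine which mapping classes
of $S$ occur as monodromy in its linear system. They are exactly those that are
induced by a smooth isotopy of $X$ and, if $\dim S$ is even, have spinor norm
one. We also determine which embedded spheres are vanishing spheres.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n+1$, and let $S$ be a
smooth member of a very ample linear system $|L|$. When $S$ travels around a loop
of smooth members, it comes back by a diffeomorphism that is well-defined up to
isotopy. These classes form the \emph{geometric monodromy group}
\[
  \Mon(S) \subseteq \Mod(S) = \pi_0 \Diff^+(S),
\]
and the problem is to say which subgroup it is. One condition is clearly
necessary: a loop of divisors is a loop of smooth submanifolds, so its monodromy
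is induced by an isotopy of $X$. This condition retains nothing of the complex
structure. We show that it is nevertheless sufficient, apart from one sign in even
dimensions, when $X$ is simply connected, $n \geq 3$, and $L$ is $4$-jet ample.

\subsection*{Earlier work}

The action of $\Mon(S)$ on homology is well understood. Beauville
\cite{Beauville} computed it for hypersurfaces and complete intersections, using
theorems of Ebeling \cite{Ebeling} and Janssen \cite{Janssen}. For curves on
simply connected surfaces, $\Mon(S)$ itself has been determined in sufficiently
ample linear systems by Banerjee and Salter \cite{BS}.

In higher dimensions, Hain \cite{Hain} deduced from work of Kreck and Su that
$\Mon(S)$ can have infinite index in $\Mod(S)$ for hypersurfaces in $\PP^4$.
Randal-Williams \cite{RW} then described $\Mon(S)$ for those hypersurfaces. To our
knowledge, this is the only earlier determination of its kind with $n \geq 3$.
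From \cite{RW} we take the ideas of working with a tangential structure and a
quadratic form on relative homology, and of using the theorems of Galatius and
Randal-Williams. That paper also relies on the explicit computation of $\Mod(S)$
by Kreck and Su. No such computation is available for general $X$ and $n$, and
the proof below does without one.

\subsection*{Thimbles and Dehn twists}

From now on, $X$ is simply connected, $n \geq 3$, and $L$ is \emph{$4$-jet ample}.
This means that $H^0(X,L) \to \bigoplus_i L/\mathfrak{m}_{p_i}^{k_i}L$ is
surjective whenever the points $p_i$ are distinct and $\sum k_i = 5$. Any product
of at least four very ample bundles has this property.

Let $U \subseteq H^0(X,L)$ be the set of sections with smooth zero locus, and let
$G = \pi_1(U,s)$, where $s$ is an equation for $S$. Then $\Mon(S)$ is the image of
$G$. By the Lefschetz theorem, the pair $(X,S)$ is $n$-connected. In particular,
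$S$ is simply connected, and we can put
\[
  \Lambda = \pi_{n+1}(X,S) = H_{n+1}(X,S;\ZZ).
\]
The intersection form of $S$ pulls back to a $(-1)^n$-symmetric form $\lambda$ on
$\Lambda$. This form may be degenerate, and $\Lambda$ may have torsion.

We recall some standard facts \cite{Lamotke}. The discriminant is an irreducible
hypersurface, so $G$ is generated by the conjugates of one meridian $\tau$. The
monodromy of $\tau$ is a Dehn twist. It is obtained by transplanting a fixed
diffeomorphism of the disk bundle $N \subseteq T^*\Sph^n$ along an embedding
$\nu \colon N \to S$, whose core is a \emph{vanishing sphere}. This sphere bounds a
thimble in $X$, with class $\delta \in \Lambda$, and $\tau$ acts on $\Lambda$ by
\[
  T_\delta(x) = x \pm \lambda(x,\delta)\delta .
\]
The thimbles of a Lefschetz pencil generate $\Lambda$, and so the orbit $G\delta$
does too.

If $n$ is even, then $T_\delta$ is a reflection, and
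$\lambda(\delta,\delta) = 2\varepsilon$ with $\varepsilon = (-1)^{n/2}$. Consider
the maximal subspaces of $H_n(S;\RR)$ on which $\varepsilon$ times the
intersection form is negative definite. The \emph{spinor norm} $\spin(f) = \pm 1$
records whether $f \in \Mod(S)$ preserves or reverses their orientation. If $n$ is
odd, we set $\spin(f) = 1$. In both cases, $\spin$ is trivial on $\Mon(S)$.

\subsection*{Bordism over $X$}

Let $\xi$ be the virtual real bundle $TX - L$. A \emph{$\xi$-structure} on a
manifold $W$ is a map $\ell \colon W \to X$ together with a stable isomorphism
between $TW$ and $\ell^*\xi$. The derivative $ds$ gives $S$ such a structure, and
we let $\Stab(S) \subseteq \Mod(S)$ be the stabilizer of its homotopy class. We say
that the mapping torus of $f$ \emph{bounds over $X$} if it is the boundary of a
compact manifold with a $\xi$-structure that extends the given one on a fiber.

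\begin{theorem} \label{thm:main}
Let $X$ be a simply connected complex projective manifold of dimension
$n+1 \geq 4$, let $L$ be $4$-jet ample, and let $S \in |L|$ be smooth. For an
orientation-preserving diffeomorphism $f$ of $S$, the following are equivalent.
\begin{enumerate}
\item[(i)] The class of $f$ lies in $\Mon(S)$.
\item[(ii)] We have $\spin(f) = 1$, and $f$ is the restriction of a diffeomorphism
of $X$ that is isotopic to the identity.
\item[(iii)] We have $\spin(f) = 1$, and the mapping torus of $f$ bounds over $X$.
\end{enumerate}
Moreover, $\Mon(S)$ is a normal subgroup of $\Stab(S)$, with finite abelian
quotient.
\end{theorem}

\section{An application to vanishing spheres}

Donaldson \cite{Donaldson} asked which Lagrangian spheres in a projective manifold
are vanishing cycles. Our proof answers the corresponding question about smooth
isotopy classes, for degenerations inside $|L|$.

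The $\xi$-structure attaches to every $x \in \Lambda$ a regular homotopy class of
immersions $\Sph^n \times D^n \to S$. Its self-intersection number $\mu(x)$ is a
quadratic refinement of $\lambda$ \cite[Theorems~1.1 and~5.2]{Wall}. For even $n$
we have $\mu(x) = \lambda(x,x)/2$, and for odd $n$ the values lie in $\ZZ/2$. Put
\[
  \Delta = \bigl\{\, x \in \Lambda \bigm| \lambda(x,\Lambda) = \ZZ
    \text{ and } \mu(x) = \mu(\delta) \,\bigr\}.
\]
We shall see that $\mu(\delta) = 1$ when $n$ is odd.

\begin{theorem} \label{thm:spheres}
An embedding $a \colon \Sph^n \to S$ is isotopic to a vanishing sphere if and only
if its class in $\pi_n(S)$ is the boundary of an element of $\Delta$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:orbit} below, $\Delta = G\delta$. The condition is
therefore necessary, and for the converse we may assume that $a$ is homotopic to
the core of $\nu$. Homotopic immersions of $\Sph^n$ differ, up to regular homotopy,
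by local double points, and these are counted by the self-intersection number. The
two embeddings are thus regularly homotopic. Hence $a$ extends to an embedding of
$N$ that is regularly homotopic to $\nu$, and Proposition~\ref{prop:embeddings}
applies.
\end{proof}

For even $n$, the conditions say that $a$ is null-homotopic in $X$, that
$a \cdot a = 2\varepsilon$, and that $a \cdot v = 1$ for some
$v \in \ker\bigl(H_n(S) \to H_n(X)\bigr)$.

\section{Proof of the main theorem}
\label{sec:proof}

This section reduces Theorem~\ref{thm:main} to three propositions, whose proofs
occupy the rest of the paper.

\subsection*{The elementary implications}

That (i) implies (ii) is the isotopy extension theorem. Now assume (ii), and let
$h_t$ be an isotopy of $X$ from the identity to an extension of $f$. The
submanifolds $h_t(S)$ sweep out a copy $T \subseteq X \times \Sph^1$ of the mapping
torus. It is co-oriented of codimension two, and is therefore the transverse zero
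set of a smooth section of a complex line bundle. Since $H^1(X) = 0$, this bundle
is the pullback of $L$. Extend the section transversely over $X \times D^2$. Its
zero set has boundary $T$ and normal bundle $L$, and so carries a $\xi$-structure.
On $S$, this structure differs from the given one by a map $S \to \Sph^1$, which is
null-homotopic. This proves (iii).

\subsection*{Reformulation}

Let $\mathcal{M}$ be the homotopy quotient, by $\Diff(S)$, of the space of
$\xi$-structures on $S$. Let $\Gamma$ be its fundamental group at the given
structure. An element of $\Gamma$ is represented by a diffeomorphism $f$ together
with a path from the given structure to its pullback by $f$. We have
homomorphisms
\[
  G \to \Gamma \twoheadrightarrow \Stab(S),
\]
and the action of $G$ on $\Lambda$ comes from an action of $\Gamma$ that preserves
$\lambda$ and $\mu$.

Give the circle its bounding framing. A path as above is then the same thing as a
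$\xi$-structure on the mapping torus of $f$ that extends the one on $S$. This
defines a homomorphism $\beta \colon \Gamma \to \Omega$ to the bordism group of
closed $(2n+1)$-manifolds with $\xi$-structure. To prove that (iii) implies (i), we
have to show that every $\gamma \in \ker\beta$ of spinor norm one maps into
$\Mon(S)$.

\subsection*{The first step}

We show in Sections~\ref{sec:homology} to~\ref{sec:normal} that $\Stab(S)$ carries
vanishing spheres, with their parametrized neighborhoods, to vanishing spheres.
This has the following consequence.

\begin{proposition} \label{prop:normal}
The subgroup $\Mon(S)$ is normal in $\Stab(S)$.
\end{proposition}

\subsection*{The second step}

Coarse information about $\Mod(S)$ is then enough to prove the next statement; see
Section~\ref{sec:solvable}.

\begin{proposition} \label{prop:solvable}
The group $\Stab(S)/\Mon(S)$ is solvable.
\end{proposition}

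\subsection*{The third step}

Let $\theta \colon B \to BO(2n)$ be the homotopy pullback of
$\xi \colon X \to BO$. On $2n$-manifolds, $\xi$-structures are the same as
$\theta$-structures in the sense of \cite{GRW1,GRW2}. The map $B \to X$ has the
$(2n-1)$-connected fiber $O/O(2n)$, and so $S \to B$ is $n$-connected. Let
$MT\theta$ be the Thom spectrum of $-\xi$ over $B$. The Pontryagin--Thom
construction factors $\beta$ as
\[
  \Gamma \xrightarrow{\ \alpha\ } \pi_1 MT\theta \longrightarrow \Omega .
\]

We use the following theorem of Galatius and Randal-Williams. Let $W$ be a compact
simply connected manifold of dimension $2n \geq 6$ with nonempty boundary, with an
$n$-connected $\theta$-structure of genus at least $g$. Then the Pontryagin--Thom
map, from the corresponding component of the moduli space of $W$ to a component of
$\Omega^\infty MT\theta$, is an isomorphism on $H_k$ for $3k \leq g-4$, with
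arbitrary local coefficients from the target. This combines stability with abelian
coefficients \cite[Section~7]{GRW1} and acyclicity in the limit
\cite[Theorem~1.5]{GRW2}.

We take $W$ to be $S$ minus an open disk. Its moduli space also has fundamental
group $\Gamma$, because the homotopy fiber of the map to $\mathcal{M}$ is that of
$S \to B$, which is simply connected. Call $u,u' \in \Lambda$ a \emph{hyperbolic
pair} if $\lambda(u,u') = 1$ and $\mu(u) = \mu(u') = 0$. The genus counts disjoint
copies of the punctured $\Sph^n \times \Sph^n$ on which the structure is standard.
By the Whitney trick, mutually orthogonal hyperbolic pairs give such copies, and
Lemma~\ref{lem:milnor} provides eight of them. We can therefore apply the theorem
for $k \leq 1$, with coefficients in the group ring of $\pi_1 MT\theta$. The
conclusion is that
\begin{equation} \label{eq:perfect}
  \text{$\alpha$ is surjective, and $\ker\alpha$ is a perfect group.}
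\end{equation}
The difference between $\alpha$ and $\beta$ is computed in
Section~\ref{sec:kernel}.

\begin{proposition} \label{prop:kernel}
The kernel of $\pi_1 MT\theta \to \Omega$ has order at most four. If
$\gamma \in \ker\beta$ has spinor norm one, then $\alpha(\gamma)$ is a multiple of
$\alpha(\tau)$.
\end{proposition}

\subsection*{Conclusion of the proof}

A perfect group has trivial image in any solvable group. By
Propositions~\ref{prop:normal} and~\ref{prop:solvable}, $\ker\alpha$ therefore maps
into $\Mon(S)$. If $\gamma \in \ker\beta$ has spinor norm one, then
$\gamma \in \tau^k \ker\alpha$ for some $k$ by Proposition~\ref{prop:kernel}. Hence
$\gamma$ maps into $\Mon(S)$, and (iii) implies (i).

We have also shown that $\Stab(S)/\Mon(S)$ is a quotient of $\pi_1 MT\theta$. This
abelian group is finite, because $\Omega$ is finitely generated and
$\Omega \otimes \QQ = H_{2n+1}(X;\QQ) = 0$. \qed

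\section{Monodromy on relative homology}
\label{sec:homology}

In this section, we compute the orbit of $\delta$ in $\Lambda$. If $g \in G$ fixes
the boundary of $x \in \Lambda$ in $H_n(S)$, then $gx - x$ is the class of a tube
in $X$. Schnell \cite{Schnell} showed that such tubes span the rational primitive
homology of $X$, using Janssen's vanishing lattices in the skew-symmetric case. We
need the orbit itself, and we obtain it from the lattice of a single singularity.
The choice of singularities follows \cite{Beauville}.

\subsection*{A Milnor fiber}

\begin{lemma} \label{lem:milnor}
Some member of $|L|$ has exactly one singular point, of type $E_6$ if $n$ is odd,
and of type $U_{12}$ if $n$ is even. Moreover, $\Lambda$ contains eight mutually
orthogonal hyperbolic pairs.
\end{lemma}

\begin{proof}
Take coordinates $z_0,\dotsc,z_n$ at a point $p$, and prescribe the $3$-jet
\[
  z_0^3 + \sum_{j \geq 2} z_j^2 \quad (n \text{ odd}), \qquad
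  z_0^3 + z_1^3 + \sum_{j \geq 3} z_j^2 \quad (n \text{ even}).
\]
The sections vanishing to order four at $p$ have no other base point, and their
quartic terms are arbitrary. A general section with the prescribed jet is thus
nonsingular away from $p$, and contains the monomial $z_1^4$, respectively $z_2^4$.
All its other terms have higher weight, so the singularity has the stated type.

Next, take a section with $4$-jet $\sum z_j^4$. Its Milnor lattice is that of the
Fermat quartic, and it maps to $\Lambda$ compatibly with the intersection forms.
Deform the Fermat quartic by replacing $z_j^4$ with $z_j^4 + \eta z_j^3$ for the
variables cubed above, and with $(z_j^2 - \eta)^2$ for those squared above. The
zero fiber then has at least four singularities of the stated type, whose Milnor
lattices are mutually orthogonal. For even $n$, each of these lattices contains two
orthogonal hyperbolic planes. For odd $n$, their sum is unimodular of rank at least
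$24$, and contains at least eleven orthogonal hyperbolic pairs for any quadratic
refinement.
\end{proof}

Move $S$ close to the first of these singular members. Then $S$ contains the Milnor
fiber $F$, which lies in a ball of $X$ and is therefore stably framed. The lattice
$H = H_n(F)$ is nondegenerate, and so embeds into $\Lambda$. A general small
perturbation inside $|L|$ is a Morsification, and creates no singularities outside
the ball. Thus the Dehn twists in a distinguished basis of $H$ come from meridians
in $G$. Let $G_F$ be the subgroup that they generate. We take $\tau$ to be one of
them, chosen so that another basis element $\delta'$ has
$\lambda(\delta,\delta') = \pm 1$.

The image of $G_F$ in $\Aut(H)$ is known \cite{Janssen,Ebeling,Beauville}.
\begin{enumerate}
\item For odd $n$, the lattice $H$ is unimodular of rank six. The image is the full
stabilizer in $\Sp(H)$ of the quadratic refinement with value $1$ on the basis.
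This refinement is $\mu$, because the twists preserve $\mu$.
\item For even $n$, the image consists of all isometries of spinor norm one that
act trivially on $H^*/H$.
\end{enumerate}
For $g \in G_F$, the map $g - 1$ on $\Lambda$ factors as $\Lambda \to H^* \to H$.
The action on $\Lambda$ is therefore determined by the action on $H$, and $G_F$
preserves every subgroup of $\Lambda$ that contains $H$.

\subsection*{Eichler transformations}

In both cases, $H$ contains two orthogonal hyperbolic pairs. Call the first one
$u,u'$, and let $\Lambda'$ be its orthogonal complement in $\Lambda$. For
$x \in \Lambda'$, and an integer $a$ representing $\mu(x)$, put
\[
  E(u,x,a)(y) = y + \lambda(y,u)x
    - (-1)^n \bigl( \lambda(y,x) + a\lambda(y,u) \bigr) u .
\]
These maps preserve $\lambda$ and $\mu$, and
$E(u,x,a)E(u,x',a') = E(u,x+x',a'')$ for a suitable $a''$. We define $E(u',x,a)$ in
the same way. The group $G_F$ has the following two properties.
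\begin{enumerate}
\item[(a)] It realizes every $E(u,x,a)$ and $E(u',x,a)$ with
$x \in H \cap \Lambda'$.
\item[(b)] It can move any element of $\Lambda$ into $\Lambda'$.
\end{enumerate}
Property (a) is immediate from the description of the image. For (b) with $n$ odd,
we have $\Lambda = H \oplus H^\perp$, and $G_F$ is transitive on the primitive
vectors of $H$ with a given value of $\mu$. So the component in $H$ can be moved
into the second hyperbolic plane. For $n$ even, identify the sum of the two planes
with the lattice of integral $2 \times 2$ matrices, the second plane being the
diagonal ones. The action of $SL_2(\ZZ) \times SL_2(\ZZ)$ is realized by $G_F$, and
it can diagonalize any matrix.

\begin{proposition} \label{prop:orbit}
We have $G\delta = \Delta$. Moreover, there is an element $b \in H$ with
$\mu(b) = 0$ and $\lambda(\delta,b) = 1$.
\end{proposition}

\begin{proof}
Let $A$ be the set of $x \in \Lambda'$ such that $E(u,x,a)$ is realized by $G$. By
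(a) with $x = 0$, this does not depend on the choice of $a$. Thus $A$ is a
subgroup, and $\Lambda_0 = \ZZ u + \ZZ u' + A$ contains $H$.

We claim that $\Lambda_0$ is invariant under $G$. It suffices to consider $T_v$ for
$v \in G\delta$. Since $G_F$ preserves $\Lambda_0$, we may assume by (b) that
$v \in \Lambda'$. Then $T_v$ fixes $u$ and $u'$, and
\[
  T_v \, E(u,x,a) \, T_v^{-1} = E(u,T_v x,a).
\]
So $T_v$ preserves $A$, as claimed. Now $\Lambda_0$ contains $\delta$, whose orbit
generates $\Lambda$. Hence $A = \Lambda'$. The same argument applies to $u'$.

Let $v \in \Delta$. By (b), we may assume $v \in \Lambda'$, and then
$\lambda(v,\Lambda') = \ZZ$. A suitable $E(u',x,a)$ takes $v$ to $v + u'$. One of
the maps $E(u,\pm v,a)$ takes this to $u' + cu$ for some integer $c$. For even $n$,
the value of $\mu$ determines $c$. For odd $n$, it determines the parity of $c$,
and $E(u,0,2)$ changes $c$ by two. Hence $\Delta$ is a single orbit.

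When $v = \delta$, all these steps can be carried out in $H$ with elements of
$G_F$. We can then take for $b$ the preimage of $\pm u$.
\end{proof}

\section{Spheres with a dual}
\label{sec:dual}

We now pass from homotopy to isotopy. Haefliger's theorem does not apply to
$n$-spheres in $S$, because $\pi_2(S) \neq 0$. The substitute is a light bulb
theorem. The method, which trades spheres with a dual for loops of spheres of one
dimension less, is that of Kosanovi\'c and Teichner \cite{KT}, and rests on ideas
of Cerf and Dax. Since we need to keep track of framings, we give the proof.

Let $t \in \pi_n SO(n+1)$ be the clutching class of $T\Sph^{n+1}$. For odd $n$, its
image in $\pi_n \Sph^n$ is $\pm 2$. For even $n$, we have $2t = 0$, and $t$ is the
image of some $\varphi \in \pi_n SO(n)$. In that case, we also write $\varphi$ for
the corresponding bundle automorphism of $N$, supported over a disk in $\Sph^n$.

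\subsection*{Loops of framed spheres}

Let $M'$ be a simply connected $2n$-manifold. Let
$\mathcal{E} \subseteq \mathcal{I}$ be the spaces of null-homotopic embeddings and
immersions $\Sph^{n-1} \to M'$ with a framing of the normal bundle. Represent $t$
by a map $\Sph^{n-1} \times [0,1] \to SO(n+1)$ that is supported in a small ball.
Rotating the framing by this map defines a loop $[t]$ at every point of
$\mathcal{E}$.

\begin{lemma} \label{lem:loops}
At any base point, every element in the kernel of
$\pi_1\mathcal{E} \to \pi_1\mathcal{I}$ is a power of $[t]$.
\end{lemma}

\begin{proof}
Let $\Sigma \subseteq \mathcal{I}$ consist of the immersions with exactly one double
point, at which the two tangent spaces are independent. It has codimension two. A
generic disk in $\mathcal{I}$ leaves $\mathcal{E}$ only at finitely many transverse
intersections with $\Sigma$. Hence the kernel is generated by conjugates of
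meridians of $\Sigma$. The loops $[t]$ are defined at all points at once, so
transport along paths preserves them. It is therefore enough to show that each
meridian is freely homotopic to $[t]^{\pm 1}$.

If we forget the framings, then $\Sigma$ is connected. Indeed, the pairs of points
in $\Sph^{n-1}$ form a connected space, and so do the $(2n-2)$-frames in $M'$. Two
elements of $\Sigma$ can thus be made to agree near the double point. What remains
of each is an embedding of $\Sph^{n-2} \times [0,1]$ into the complement of a ball.
These are homotopic relative to the boundary, because $M'$ is simply connected and
both spheres are null-homotopic. By general position, they are isotopic.

A change of framing is a map $\Sph^{n-1} \to O(n+1)$. We can take it to be constant
near the support of $t$, and it then carries $[t]$ to $[t]^{\pm 1}$. So it suffices
to compute one meridian.

Whitney's immersion $\RR^{n+1} \to \RR^{2n+2}$ \cite{Whitney} has a single double
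point and is standard outside a compact set. It commutes with the projections to
two of the coordinates, and its normal bundle relative to infinity has class
$\pm t$. Implanting it in a small standard sphere gives a family of unframed
immersions, parametrized by $\Sph^2$, that meets $\Sigma$ once. Frame this family
over a small disk around that point, and also over the complementary disk. Along
the common circle, the first framing gives a meridian, and the second gives a loop
that is trivial in $\mathcal{E}$. The two framings differ by $\pm t$.
\end{proof}

\subsection*{From regular homotopy to isotopy}

\begin{lemma} \label{lem:bulb}
Let $M$ be a simply connected $2n$-manifold, and let $\nu_0,\nu_1 \colon N \to M$ be
regularly homotopic embeddings. Suppose that some embedded $n$-sphere with trivial
normal bundle has intersection number one with their cores. Then either $\nu_1$ is
isotopic to $\nu_0$, or else $n$ is even, $t \neq 0$, and $\nu_1$ is isotopic to
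$\nu_0\varphi$.
\end{lemma}

\begin{proof}
Follow the regular homotopy on a small ball $D \subseteq N$, centered on the core,
by an ambient isotopy. We may then assume that the regular homotopy is constant on
$D$. Let $b$ be the dual sphere, arranged to cross the cores at the center of $D$
with positive sign. By Whitney moves applied to $\nu_0$ and $\nu_1$ away from $D$,
we make this the only intersection of $b$ with either core.

Let $M'$ be the result of surgery on $b$. It is simply connected, it contains a new
sphere $c \cong \Sph^{n-1}$, and $M' \setminus c \cong M \setminus b$. The two cores
become disks $e_0,e_1 \colon D^n \to M'$ with boundary $c$. A trivialization of
$T^*\Sph^n$ away from the center of $D$ frames both disks, and the framed disks
agree near $c$.

We claim that $e_0$ and $e_1$ are regularly homotopic as framed disks, relative to
the boundary. By the Smale--Hirsch theorem, the obstruction is a difference class
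in $\pi_n \Fr(M')$. Here $\Fr$ is the frame bundle, which in this range we may
replace by the stable frame bundle. The class comes from $M \setminus b$, and it
vanishes in $\pi_n \Fr(M)$ by hypothesis. It therefore vanishes in $\pi_n \Fr(C)$,
where $C$ is the trace of the surgery. Since $c$ bounds $e_0$, we have
$C \simeq M' \vee \Sph^n$, the sphere being the core of $\nu_0$. The stable tangent
bundle is trivial on this sphere. Thus $\Fr(M')$ is a homotopy retract of $\Fr(C)$,
and the claim follows.

With no condition on the boundary, the spaces of framed embeddings and of framed
immersions of $D^n$ are both equivalent to $\Fr(M')$. Our regular homotopy can thus
be deformed, with fixed ends, into an isotopy $e_s$ of framed disks. Frame the
boundary of $e_s$ by the inward normal, followed by the frame of the disk. This
gives a loop in $\mathcal{E}$ that is trivial in $\mathcal{I}$. By
Lemma~\ref{lem:loops} and isotopy extension, we may assume that all $e_s$ have
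boundary $c$, and that the boundary frame rotates by $kt$ for some $k \in \ZZ$.

Suppose that $n$ is odd. The inward normals sweep out the normal sphere of $c$ with
degree $\pm 2k$, and this sphere is a parallel copy of $b$. So the classes of the
two cores in $H_n(M)$ differ by $\pm 2k[b]$. They are equal, and $[b]$ has infinite
order. Hence $k = 0$.

Suppose that $n$ is even. We may then take $k \in \{0,1\}$, with $k = 0$ if $t = 0$.
If $k = 1$, we represent the rotation by $\pm\varphi$, so that it fixes the inward
normal. Either sign is allowed, because $2t = 0$.

In all cases, the inward normal is now constant, and we can straighten the $e_s$ so
that they agree near $c$ as unframed disks. They then define an isotopy between the
two cores in $M$. This isotopy matches the identifications of the normal bundles
with $T^*\Sph^n$ if $k = 0$, and matches them up to $\varphi$ if $k = 1$.
\end{proof}

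\section{Normality of the monodromy group}
\label{sec:normal}

\subsection*{The second framing}

For odd $n$, Lemma~\ref{lem:bulb} leaves no ambiguity. For even $n$, we show that
the second possibility is produced by the square of a Dehn twist. (The
nontriviality of such squares is studied in \cite{KRW}.)

\begin{proposition} \label{prop:embeddings}
Every embedding $N \to S$ that is regularly homotopic to $\nu$ is isotopic to
$g\nu$ for some $g \in \Mon(S)$.
\end{proposition}

\begin{proof}
The class $b$ in Proposition~\ref{prop:orbit} is represented by a sphere in $F$ with
trivial normal bundle. So Lemma~\ref{lem:bulb} applies to $\nu$, both in $S$ and in
the interior of $F$. We only have to treat $\nu\varphi$, for $n$ even and
$t \neq 0$.

Let $\nu'$ and $\tau'$ be the embedding and the twist that belong to $\delta'$. The
square of $\tau'$ acts trivially on $H_n(F) = \pi_n(F)$, and preserves the stable
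framing of $F$ up to homotopy. By the Smale--Hirsch theorem, $\tau'^2\nu$ is
regularly homotopic to $\nu$ in $F$. It is therefore isotopic in $F$ to $\nu$ or to
$\nu\varphi$. We assume the former, and derive a contradiction.

Let $Z \to D^2$ be the Lefschetz fibration with fiber $F$ whose vanishing spheres are
those of the distinguished basis, with $\nu'$ listed twice in succession. Then
$Z \simeq \Sph^{n+1}$. The two thimbles over $\nu'$ form a sphere that generates
$H_{n+1}(Z)$. Its normal bundle is $T\Sph^{n+1}$, because the Lefschetz fibration
with fiber $N$ and two critical points is the disk bundle of $T^*\Sph^{n+1}$.

A circle around these two critical values has monodromy $\tau'^2$. By our
assumption, transporting $\nu$ along this circle sweeps out an embedded tube
$\Sph^n \times \Sph^1 \subseteq Z$. Its normal bundle is the pullback of
$T^*\Sph^n \oplus \RR$, and is thus trivial. Its intersection number with a thimble
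running from one of the two critical points to the boundary is
$\pm\lambda(\delta,\delta') = \pm 1$. Hence the tube generates $H_{n+1}(Z)$.

The circle factor of the tube bounds an embedded $2$-disk in $Z$, whose interior
misses the tube. We use it for an ambient surgery. This is possible because the
Stiefel manifold of $n$-frames in $\RR^{2n}$ is simply connected. The normal framing
extends over the surgery, after we correct it, if necessary, by a map
$\Sph^1 \to SO(n)$. The result is an embedded $\Sph^{n+1}$ with trivial normal
bundle that generates $H_{n+1}(Z)$. But for $k \geq 4$, homotopic embeddings of
$\Sph^k$ into a $2$-connected $2k$-manifold are isotopic \cite{Haefliger}. So
$T\Sph^{n+1}$ is trivial, contrary to $t \neq 0$.
\end{proof}

\subsection*{Conclusion of the argument}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
It suffices to show that $f\tau f^{-1} \in \Mon(S)$ for every $f \in \Stab(S)$. Lift
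$f$ to $\gamma \in \Gamma$. Since $\Gamma$ preserves $\Delta$, we may multiply by an
element of $G$ and assume that $\gamma\delta = \delta$.

An embedding $N \to S$, together with a null-homotopy in $X$, determines both a class
in $\Lambda$ and a stable framing of $N$. The framing comes from trivializing $\xi$
along the null-homotopy. Applying $\gamma$ to $\nu$ and its thimble, we get $f\nu$
with a null-homotopy. Its class is $\gamma\delta = \delta$, and it induces the same
stable framing as $\nu$.

Choose a homotopy between these two representatives of $\delta$. It gives a homotopy
$h_s \colon N \to S$ from $\nu$ to $f\nu$, along which $TS$ is stably trivialized.
Comparing with the framing of $N$, we get stable isomorphisms $TN \to h_s^*TS$ that
join the derivatives of $\nu$ and $f\nu$. They can be destabilized, because
$N \simeq \Sph^n$ and $O/O(2n)$ is $(2n-1)$-connected. By the Smale--Hirsch theorem,
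$f\nu$ is regularly homotopic to $\nu$.

By Proposition~\ref{prop:embeddings}, $f\nu$ is isotopic to $g\nu$ for some
$g \in \Mon(S)$. Hence $f\tau f^{-1} = g\tau g^{-1}$ in $\Mod(S)$.
\end{proof}

\section{Solvability of the quotient}
\label{sec:solvable}

This section proves Proposition~\ref{prop:solvable}. Let $P$ be the unimodular
lattice $H_n(S)/\mathrm{torsion}$, and let $V \subseteq P$ be the image of
$\Lambda$. By the Hard Lefschetz theorem, $V$ is nondegenerate. Write
$G_V \subseteq \Gamma_V$ for the images of $G$ and $\Gamma$ in $\Aut(V)$. It is
enough to show that both $\Gamma_V/G_V$ and the kernel $K$ of
$\Stab(S) \to \Gamma_V$ are solvable.

\subsection*{The kernel}

By the Lefschetz theorem and Poincar\'e duality, $\Stab(S)$ acts trivially on
$H_k(S)$ for $k \neq n$, and on the torsion of $H_n(S)$. It also acts trivially on
the cokernel $H_n(X)$ of $\Lambda \to H_n(S)$. Hence $K$ acts nilpotently on
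$H_*(S)$. A group of homotopy classes of self-equivalences of a simply connected
finite complex is nilpotent if it acts nilpotently on homology \cite{DZ}.

It remains to consider the mapping classes that are homotopic to the identity. By
Cerf's theorem \cite{Cerf}, isotopy and pseudo-isotopy agree on $S$. These classes
therefore form a quotient of the structure group of $S \times [0,1]$ relative to its
boundary. In the surgery exact sequence \cite[Chapter~10]{Wall}, this group lies
between $L_{2n+2}(\ZZ)$ and the abelian group of normal invariants. It is thus
solvable, and so is $K$.

\subsection*{The discriminant}

Let $P'$ be the image of $P$ in $V^*$. For $\gamma \in \Gamma_V$, we have
$(\gamma - 1)P' \subseteq V$. Dually,
$(\gamma - 1)V^* \subseteq P \cap V_{\QQ} \subseteq P'$. Thus $\Gamma_V$ acts on
$V^*/V$ through an abelian group. The kernel $\Gamma_V^\sharp$ of this action
contains $G_V$, and we have to show that $\Gamma_V^\sharp/G_V$ is solvable.

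The image of $\Delta$ generates $V$, is a single orbit of $G_V$, and contains two
elements with intersection number one. It is thus a vanishing lattice.

\subsection*{The even case}

Ebeling \cite{Ebeling} proved the following for every symmetric vanishing lattice
that contains the one of $U_{12}$: its monodromy group consists of all isometries of
spinor norm one that act trivially on $V^*/V$. (See also \cite{Beauville}.) Hence
$G_V$ has index at most two in $\Gamma_V^\sharp$.

\subsection*{The odd case}

Janssen \cite[Theorem~2.5]{Janssen} proved that the monodromy group of a
skew-symmetric vanishing lattice contains every isometry that acts trivially on
$V^*/2V$. Consider the nondegenerate symplectic $\mathbb{F}_2$-space
$V_2 = V/(V \cap 2V^*)$. We claim that $G$ and $\Gamma$ have the same image in
$\Sp(V_2)$.

Let $v \in \Lambda$ have $\mu(v) = 1$ and nonzero image in $V_2$. Then $v$ is
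congruent modulo $2\Lambda$ to an element of $\Delta$. Indeed, by (b) we may assume
that $v \in \Lambda'$, and then $v + 2u \in \Delta$. So $G$ realizes the transvection
in the image of $v$. If $\mu$ does not descend to $V_2$, this gives all
transvections, which generate $\Sp(V_2)$. If $\mu$ descends, then $\Gamma$ preserves
it, and we get all orthogonal transvections. These generate the orthogonal group,
because $\dim V_2 \geq 6$. This proves the claim.

It follows that $\Gamma_V^\sharp = G_V \cdot J$, where $J$ consists of the elements
that act trivially on both $V^*/V$ and $V_2$. The group $J$ acts trivially on the
successive quotients of
\[
  2V \subseteq V \cap 2V^* \subseteq V \subseteq V^*,
\]
since the first of them embeds into $2V^*/2V \cong V^*/V$. Its image in
$\Aut(V^*/2V)$ is therefore nilpotent, and the kernel lies in $G_V$ by Janssen's
theorem. This finishes the proof of Proposition~\ref{prop:solvable}. \qed

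\section{The bordism class of a Dehn twist}
\label{sec:kernel}

It remains to prove Proposition~\ref{prop:kernel}. Let $R$ be the kernel of
$\pi_1 MT\theta \to \Omega$.

\subsection*{The size of the kernel}

The group $R$ is a quotient of the relative bordism group of the pair $(X,B)$ in
dimension $2n+2$. Its elements are manifolds with $\xi$-structure, together with a
lift of the boundary to $B$. The spectral sequence of the fibration $B \to X$
computes it from the groups
\[
  H_p\bigl(X; \pi_q^s(O/O(2n))\bigr), \qquad p + q = 2n+1 .
\]
These vanish for $q < 2n$, and also for $p = 1$, because $X$ is simply connected.
Hence $R$ is a quotient of $\pi_{2n+1}(O/O(2n))$. This group is $\ZZ/4$ for odd $n$,
and $\ZZ/2 \oplus \ZZ/2$ for even $n$ \cite{Paechter}.

\subsection*{The odd case}

The mapping torus of $\tau$ bounds the family of divisors over a disk, which has one
critical point. Away from this point, the vertical tangent bundle gives a lift to
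$B$. Near the point, that bundle is the kernel of $\sum z_j \, dz_j$. Up to sign,
$\alpha(\tau)$ is therefore the image of the class of
\[
  \Sph^{2n+1} = U(n+1)/U(n) \longrightarrow O/O(2n).
\]
The composition with the projection to $O/O(2n+1)$ is the inclusion of the bottom
cell, which generates $\pi_{2n+1}(O/O(2n+1)) = \ZZ/2$. So the class generates
$\ZZ/4$, and $\alpha(\tau)$ generates $R$.

\subsection*{The even case}

By \eqref{eq:perfect}, the spinor norm and the determinant on $H_n(S;\RR)$ factor
through $\alpha$. As before, $\alpha(\tau) \in R$. It has spinor norm $1$ and
determinant $-1$. Since $|R| \leq 4$, it suffices to find an element of $\ker\beta$
with spinor norm $-1$.

Choose $x = u \pm u'$ with $\lambda(x,x) = -2\varepsilon$, and represent it by an
embedded sphere in $F$. Its normal bundle is stably trivial, and is therefore
determined by its Euler number. So the sphere is the core of an orientation-reversing
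embedding $N \to F$. Since $n$ is even, $\pi_n SO(n) \to \pi_n SO$ is surjective.
After composing with a bundle automorphism, we may thus assume that the stable
framing of $F$ pulls back to the one induced by $\nu$, followed by a constant
reflection.

We can now transplant the model Dehn twist along this embedding, together with its
homotopy of framings and its local null-bordism. The result is an element of
$\ker\beta$ that acts as the reflection in $x$, and so has spinor norm $-1$. This
proves Proposition~\ref{prop:kernel}, and completes the proof of
Theorem~\ref{thm:main}. \qed

\section{Further remarks and questions}

\subsection*{Exotic spheres}

Let $f$ be supported in a disk of $S$, and let $\Sigma_f$ be the corresponding
homotopy $(2n+1)$-sphere. The mapping torus of $f$ is
$(S \times \Sph^1) \mathbin{\#} \Sigma_f$. If $\Sigma_f$ bounds a parallelizable
manifold, then condition (iii) holds. All such diffeomorphisms are therefore
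monodromies, and in particular products of algebraic Dehn twists and their inverses.

\subsection*{The hypotheses}

Beyond very ampleness, the positivity of $L$ was used only in
Lemma~\ref{lem:milnor}. Both theorems hold for every very ample bundle that
satisfies the conclusion of that lemma. The assumption $n \geq 3$ enters through the
Whitney trick and through \eqref{eq:perfect}, and we make no claim about surfaces.

Section~\ref{sec:kernel} shows that the condition on the spinor norm cannot be
removed from (iii) when $n$ is even. We have not decided the same point for (ii).

\begin{question}
Let $n$ be even. For which $(X,L)$ does some isotopy of $X$ induce a diffeomorphism
of $S$ with spinor norm $-1$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BS} I.~Banerjee and N.~Salter, \emph{Monodromy and vanishing cycles for
sufficiently ample linear systems on simply connected surfaces}, arXiv:2512.04018.

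\bibitem{Beauville} A.~Beauville, \emph{Le groupe de monodromie des familles
universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in
Math.\ 1194, Springer, 1986, 8--18.

\bibitem{Cerf} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions
diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ.\ Math.\
IH\'ES 39 (1970).

\bibitem{Donaldson} S.~K.~Donaldson, \emph{Polynomials, vanishing cycles and Floer
homology}, in Mathematics: Frontiers and Perspectives, Amer.\ Math.\ Soc., 2000.

\bibitem{DZ} E.~Dror and A.~Zabrodsky, \emph{Unipotency and nilpotency in homotopy
equivalences}, Topology 18 (1979).

\bibitem{Ebeling} W.~Ebeling, \emph{An arithmetic characterisation of the symmetric
monodromy groups of singularities}, Invent.\ Math.\ 77 (1984).

\bibitem{GRW1} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for
moduli spaces of high dimensional manifolds.~I}, J.\ Amer.\ Math.\ Soc.\ 31 (2018).

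\bibitem{GRW2} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for
moduli spaces of high dimensional manifolds.~II}, Ann.\ of Math.\ 186 (2017).

\bibitem{Haefliger} A.~Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es
dans vari\'et\'es}, Comment.\ Math.\ Helv.\ 36 (1961).

\bibitem{Hain} R.~Hain, \emph{Mapping class groups of simply connected K\"ahler
manifolds}, arXiv:2304.01410.

\bibitem{Janssen} W.~A.~M.~Janssen, \emph{Skew-symmetric vanishing lattices and their
monodromy groups}, Math.\ Ann.\ 266 (1983).

\bibitem{KRW} A.~Keating and O.~Randal-Williams, \emph{On the order of Dehn twists},
New York J.\ Math.\ 29 (2023).

\bibitem{KT} D.~Kosanovi\'c and P.~Teichner, \emph{A space level light bulb theorem
in all dimensions}, Comment.\ Math.\ Helv.\ 99 (2024).

\bibitem{Lamotke} K.~Lamotke, \emph{The topology of complex projective varieties
after S.~Lefschetz}, Topology 20 (1981).

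\bibitem{Paechter} G.~F.~Paechter, \emph{The groups $\pi_r(V_{n,m})$.~I}, Quart.\ J.\
Math.\ Oxford 7 (1956).

\bibitem{RW} O.~Randal-Williams, \emph{Monodromy and mapping class groups of
$3$-dimensional hypersurfaces}, arXiv:2308.06397.

\bibitem{Schnell} C.~Schnell, \emph{Primitive cohomology and the tube mapping},
Math.\ Z.\ 268 (2011).

\bibitem{Wall} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer.\
Math.\ Soc., 1999.

\bibitem{Whitney} H.~Whitney, \emph{The self-intersections of a smooth $n$-manifold
in $2n$-space}, Ann.\ of Math.\ 45 (1944).

\end{thebibliography}

\end{document}
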